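\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[parfill]{parskip}
\usepackage[colorlinks]{hyperref}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hs}{\nabla^2_{\mathrm{sp}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\GS}{GS}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{The Edge Universality of Spin Glass Hessians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Hessian of a spherical mixed $p$-spin glass at a ground state or a Gibbs sample. For every mixture, we show that there are no outlier eigenvalues at any near-ground state, removing the evenness assumption from a theorem of Sellke. For mixtures containing an even power and a higher power, we prove that the top eigenvalues have GOE edge statistics. This holds at every positive temperature, and at the ground state whenever it is not marginally stable. The proof uses a monotone coupling with the GOE and an interpolation between the Hessians of the pure components.
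\end{abstract}

\tableofcontents

\section{Introduction}

The stability of a glassy state is determined by the edge of its Hessian spectrum. In a spherical spin glass, the Hessian at a fixed point is a shifted GOE matrix. The ground state, however, is chosen by the disorder, typically from exponentially many critical points. Moving an extreme GOE eigenvalue also costs only an exponential factor in probability. So this choice could change the edge statistics, or even create outliers.

The Kac--Rice formula \cite{ABC} controls the ground state when annealed counts of critical points are accurate. This covers topologically trivial models and models with one step of replica symmetry breaking (RSB); see \cite{Sub,BSZ,HS2}, and \cite{XZ} for the Euclidean landscapes of \cite{FL}. Many mixtures lie outside this class \cite{AZ}. Dembo and Subag \cite{DS} describe the macroscopic landscape around a Gibbs sample for generic models under a finite RSB condition.

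The closest work is by Sellke \cite{Sel}. For every mixture he identifies the upper edge $\lambda_+\le0$ of the bulk Hessian spectrum at near-ground states. For even mixtures, possibly with an external field, he also excludes eigenvalues above this edge, using an interpolation bound for two coupled replicas. For these models, marginal stability is therefore equivalent to full RSB endpoint behavior. He notes that the absence of outliers is natural to expect in general. His estimates have precision $o(1)$ and do not reach the scale $N^{-2/3}$ of edge fluctuations.

In this paper we exclude outliers for all mixtures, which completes that equivalence. For a large class of mixtures we then show that the top eigenvalues agree with those of the GOE up to $N^{-3/4+\varepsilon}$, after a shift by the radial derivative and a rescaling. The number of levels of RSB plays no role. The proof has three steps.
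\begin{enumerate}
\item Show that the Hessian at a Gibbs sample is a log-concave perturbation of the GOE, with a force whose trace norm is bounded on average, uniformly in the temperature.
\item Transport it to the GOE along a flow that widens every eigenvalue gap. This bounds the top eigenvalue from above.
\item Compare it with a matrix that has an independent GOE component of order one. This bounds the top eigenvalue from below.
\end{enumerate}

Step 3 is the delicate one, since a force of bounded trace norm can change the edge statistics. It does so in the pure $2$-spin model. In a mixed model each pure component has its own Hessian. We vary the weights of these Hessians in a direction for which the force has a sign, up to a small error, and the total variance decreases. The lost variance is replaced by an independent GOE matrix.

Several tools are borrowed. The flow in Step 2 is that of Otto and Villani \cite{OV}, which Kim and Milman \cite{KM} used to extend Caffarelli's contraction theorem \cite{Caf}. Log-concavity of the disorder given a Gibbs sample also appears in recent work on lattice spin glasses \cite{EA,LR}. Studying near-maximizers by adding an independent copy of the field is standard \cite{Cha}. Our resolvent estimate follows the method of \cite{PS}. As in \cite[Section 3.3]{AC}, we locate the top eigenvalue by combining its concentration with estimates in expectation.

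Section 2 states the results and carries out Step 1. Section 3 constructs the coupling and excludes outliers. Section 4 proves universality, with one estimate deferred to the appendix.

\section{Derivation of the planted law}

\subsection{The Model and Main Results}

Let $S_N=\{x\in\mathbb R^N:|x|^2=N\}$, $n=N-1$ and $R(x,y)=x\cdot y/N$. With independent standard Gaussian coefficients, set
\[
H_p(x)=N^{-\frac{p-1}2}\sum_{i_1,\dots,i_p}g_{i_1\dots i_p}x_{i_1}\cdots x_{i_p},\qquad H=\sum_{p\ge1}\gamma_pH_p,\qquad \gamma_p\ge0 .
\]
Then $\E H(x)H(y)=N\xi(R(x,y))$, where $\xi(q)=\sum_p\gamma_p^2q^p$. We always assume that $\xi$ is not linear and has radius of convergence greater than $1$. Put $\sigma=\sqrt{\xi''(1)}$. The Riemannian Hessian on $S_N$ is
\[
\hs H(x)=\sigma W(x)-r(x)I,\qquad W(x)=\sigma^{-1}\nabla^2H(x)\big|_{x^\perp},\qquad r(x)=\frac{x\cdot\nabla H(x)}N,
\]
where $|_{x^\perp}$ denotes compression to $x^\perp$.

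For $\beta<\infty$, let $x_\beta$ be a sample from the Gibbs measure $Z^{-1}e^{\beta H(y)}dy$. Here $dy$ is the uniform probability measure on $S_N$. Gibbs averages are written $\langle\cdot\rangle$. Let $x_\infty$ be a maximizer of $H$ on $S_N$, and let
\[
A_\delta=\{x\in S_N:H(x)\ge\max H-\delta N\}.
\]
The maximum is convex in each coefficient tensor, hence almost surely differentiable in it. So all maximizers share the same $x^{\otimes p}$ when $\gamma_p>0$. Thus $x_\infty$ is almost surely unique, up to sign if $\xi$ is even. The sign does not affect the Hessian.

Eigenvalues are ordered as $\lambda_1\ge\dots\ge\lambda_n$. A GOE matrix is a real symmetric matrix with density proportional to $e^{-N\Tr G^2/4}$, of size $n$ unless stated otherwise. We write $\|\cdot\|$ and $\|\cdot\|_1$ for the operator and trace norms. Gradients and Lipschitz constants in a matrix variable refer to the Hilbert--Schmidt norm. Constants may depend on $\xi$ and on parameters declared fixed, but not on $N$, and $N$ is always large. An event has overwhelming probability if its complement has probability $O(N^{-K})$ for every $K$.

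We use the following known results.
\begin{enumerate}
\item[(I1)] \cite[Proposition 2.3]{HS1}. With probability $1-e^{-cN}$, for $0\le k\le2$ and $x,y\in S_N$,
\[
\|\nabla^kH(x)\|\le CN^{1-k/2},\qquad\|\nabla^kH(x)-\nabla^kH(y)\|\le CN^{(1-k)/2}|x-y| .
\]
We call such $H$ regular. For regular $H$, the function $H(x)/N$ and the eigenvalues of $W(x)$ and $\hs H(x)$ are $CN^{-1/2}$-Lipschitz in $x$.
\item[(I2)] \cite{CS}. The limit $\GS(\xi)=\lim N^{-1}\E\max H$ exists and is an infimum of functionals that are affine in $\xi$.
\item[(I3)] \cite[Proposition 1.2]{Sel}. There is a constant $r_\xi$ with $\lambda_+:=2\sigma-r_\xi\le0$ such that the following holds. For each $\varepsilon>0$ there is $\delta>0$ such that, with probability $1-e^{-cN}$, all $x\in A_\delta$ satisfy $|r(x)-r_\xi|\le\varepsilon$ and $\lambda_1(\hs H(x))\ge\lambda_+-\varepsilon$. The case $\lambda_+=0$ is exactly the full RSB endpoint behavior of \cite{Sel}.
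\item[(I4)] \cite{EYY}. By rigidity and the local semicircle law, a GOE matrix satisfies $\E\lambda_1=2+O(N^{-1/2})$ and $\E\lambda_{\lfloor\sqrt N\rfloor}=2+o(1)$. With overwhelming probability, $\#\{i:\lambda_i\ge2-s\}\le CNs^{3/2}$ for all $s\ge N^{-1/2}$. If $N^{-1/2}\le\kappa=o(1)$, then $N^{-1}\E\Tr(G-2-\mathrm i\kappa)^{-1}=-1+o(1)$.
\end{enumerate}

For universality we assume that
\begin{equation}\label{A}
\gamma_p>0\ \text{ and }\ \gamma_{p'}>0\quad\text{for some even $p\ge2$ and some $p'>p$.}\tag{A}
\end{equation}
This includes every even model that is not pure, every $2+p$ model, and every model whose coefficients are all positive.

\begin{theorem}[Edge universality]\label{main}
Assume \eqref{A}. Let $\beta\in[0,\infty)$ be fixed, or let $\beta=\infty$ and $\lambda_+<0$. Then $W(x_\beta)$ can be coupled with a GOE matrix $G$ so that, for every fixed $\varepsilon>0$,
\[
\E\max_{i\le n/2}\big|\lambda_i(W(x_\beta))-\lambda_i(G)\big|\le N^{-3/4+\varepsilon}.
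\]
\end{theorem}

In particular, let $\mu_i$ be the eigenvalues of $\sigma^{-1}\hs H(x_\beta)$. For fixed $k$ and Lipschitz $f$,
\[
\Big|\E f\big((N^{2/3}(\mu_1-\mu_i))_{i\le k}\big)-\E f\big((N^{2/3}(\lambda_1(G)-\lambda_i(G)))_{i\le k}\big)\Big|\le N^{-1/12+\varepsilon}.
\]
Moreover $N^{2/3}(\mu_1+r(x_\beta)/\sigma-2)$ converges to the GOE Tracy--Widom law \cite{TW}.

\begin{theorem}[No outliers]\label{out}
For every $\xi$ there is $c_0>0$ with the following property. For each fixed $\varepsilon\in(0,1]$, with probability $1-e^{-cN}$,
\[
\|W(x)\|\le2+\varepsilon\qquad\text{for all }x\in A_{c_0\varepsilon^6}.
\]
\end{theorem}

Together with (I3), this shows that for each $\varepsilon>0$ there is $\delta>0$ such that, with probability $1-e^{-cN}$,
\begin{equation}\label{top}
|\lambda_1(\hs H(x))-\lambda_+|\le\varepsilon\qquad\text{for all }x\in A_\delta .
\end{equation}
This is \cite[Theorem 1.3]{Sel} without the evenness assumption.

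\begin{remark}
Some restriction on the model is needed in Theorem \ref{main}. For $\xi(q)=q^2$, the spectrum of $W(x_\infty)$ is that of an $N\times N$ GOE matrix with its top eigenvalue removed. We do not determine the edge statistics at ground states with $\lambda_+=0$, or for mixtures that violate \eqref{A}. In those cases Theorem \ref{couple} still gives $\lambda_1(W(x_\beta))\le2+O(N^{-2/3})$ in probability.
\end{remark}

\subsection{The Gaussian Decomposition}

Let $\beta<\infty$ and fix $x_0\in S_N$. Define the planted law
\[
\PP_\beta(dH)=Z^{-1}e^{\beta H(x_0)}\,\PP(dH).
\]
If $f(H,x)$ is invariant under simultaneous rotations of $H$ and $x$, then $\E f(H,x_\beta)=\E_\beta f(H,x_0)$. In particular, rotation invariant events have the same probability under $\PP$ and $\PP_\beta$. Write $R=R(x_0,y)$, and let $y_\perp$ be the projection of $y$ onto $x_0^\perp$.

Let $\mathcal P=\{p\ge2:\gamma_p>0\}$ and $s_p=\gamma_p\sqrt{p(p-1)}$, so that $\sum s_p^2=\sigma^2$. For $a\in\ell^2(\mathcal P)$ define
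\[
W_a=\sum_{p\in\mathcal P}a_p\frac{\nabla^2H_p(x_0)|_{x_0^\perp}}{\sqrt{p(p-1)}},\qquad k_a(q)=\sum_{p\in\mathcal P}a_ps_pq^{p-2}.
\]
The matrix $W(x_0)$ equals $W_{\bar a}$ for the unit vector $\bar a=(s_p/\sigma)_p$. Note that $k_a(1)=\sigma\,a\cdot\bar a$ and that $|k_a|\le\sigma|a|$ on $[-1,1]$. Differentiating the covariance of $H_p$ gives, under $\PP$ and for symmetric $B,B'$,
\begin{equation}\label{cov}
\begin{aligned}
\Cov(\Tr W_aB,\Tr W_bB')&=\tfrac2N(a\cdot b)\Tr BB',\\
\Cov(\Tr W_aB,H(y))&=\tfrac1Nk_a(R)\,y_\perp^TBy_\perp .
\end{aligned}
\end{equation}
So for $|a|=1$ the matrix $W_a$ is GOE under $\PP$, and
\begin{equation}\label{dec}
H(y)=\widetilde H(y)+\tfrac12k_a(R)\,y_\perp^TW_ay_\perp,
\end{equation}
where $\widetilde H$ is a Gaussian field independent of $W_a$. Define the forces
\[
F_a=\frac\beta N\langle k_a(R)\,y_\perp y_\perp^T\rangle,\qquad F=\frac\beta N\langle y_\perp y_\perp^T\rangle .
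\]
They satisfy $-\sigma|a|F\preceq F_a\preceq\sigma|a|F$ and $\|F_a\|_1\le\sigma|a|\Tr F$.

\subsection{Force Estimate}

For $x\in S_N$ let $\zeta_x(y)=N\xi(R(x,y))$, and write $\zeta=\zeta_{x_0}$. The Cameron--Martin shift $H\mapsto H+t\zeta$ leaves every $W_a$ unchanged.

\begin{lemma}\label{force}
Let $\chi(H)\in[0,1]$ be measurable, and suppose that $t\mapsto\chi(H+t\zeta)$ is $N$-Lipschitz. Then, uniformly in $\beta<\infty$,
\[
\E_\beta[\chi\Tr F]\le C\,\PP_\beta(\chi>0)^{1/2}.
\]
This applies in particular to $\chi=1$, and to the indicator of any event determined by $W_a$.
\end{lemma}

\begin{proof}
Let $\chi'$ be the derivative along the shift. Integration by parts in the Gaussian variable $H(x_0)$ gives
\[
\E_\beta[\chi H(x_0)]=\E_\beta\chi'+\beta N\,\E_\beta\big[\chi\langle\xi(1)-\xi(R)\rangle\big].
\]
Almost surely $|\chi'|\le N\one_{\chi>0}$. Also $\E_\beta H(x_0)^2\le\E\max H^2\le CN^2$. Finally,
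\[
\xi(1)-\xi(R)\ge(1-R^2)\sum_{p\ge2}\gamma_p^2,\qquad \Tr F=\beta\langle1-R^2\rangle .
\]
The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{logc}
Let $|a|=1$. Under $\PP_\beta$, the law of $W_a$ has a density $e^{-U}$ with respect to the GOE. The function $U$ is smooth, convex and invariant under orthogonal conjugation. For given $N$ and $\beta$, its derivatives of each positive order are bounded. Uniformly in $\beta$ and $a$,
\[
\E_\beta\|\nabla U(W_a)\|_1\le CN .
\]
\end{lemma}

\begin{proof}
By \eqref{dec},
\[
e^{-U(W)}=\E_{\widetilde H}\exp\Big(\beta\widetilde H(x_0)-\log\int e^{\beta\widetilde H(y)+\frac\beta2k_a(R)y_\perp^TWy_\perp}dy\Big).
\]
The exponent is jointly concave in $(\widetilde H,W)$. Pr\'ekopa's theorem says that marginals of log-concave functions are log-concave. Applying it to finitely many Gaussian coordinates of $\widetilde H$ and passing to the limit shows that $U$ is convex. Invariance follows from the rotations that fix $x_0$.

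The $W$-derivatives of the exponent are cumulants of bounded variables. Hence $|\nabla^je^{-U}|\le C_{j,N,\beta}\,e^{-U}$, which bounds the derivatives of $U$. Differentiating once gives $\nabla U(W_a)=\frac N2\E_\beta[F_a\mid W_a]$. Lemma \ref{force} now gives the last claim.
\end{proof}

\section{Comparison with the GOE}

\subsection{A Monotone Coupling}

Enlarge $\PP_\beta$ by a GOE matrix $G$ independent of $H$. For $|a|\le1$ set
\[
X_a=W_a+\sqrt{1-|a|^2}\,G .
\]
Then $X_0$ is GOE, and the spectrum of $X_{\bar a}$ has the law of the spectrum of $W(x_\beta)$.

\begin{theorem}\label{couple}
For every $\xi$, the following holds uniformly in $\beta<\infty$ and $|a|\le1$.
\begin{enumerate}
\item[(i)] $X_a$ can be coupled with a GOE matrix $G'$ so that the differences $d_i=\lambda_i(G')-\lambda_i(X_a)$ satisfy
\[
d_1\ge d_2\ge\dots\ge d_n,\qquad\E\sum_i|d_i|\le C .
\]
\item[(ii)] If $f$ is real and $L$-Lipschitz, then $\PP_\beta(|f(X_a)-\E_\beta f(X_a)|>s)\le2e^{-Ns^2/(4L^2)}$.
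\end{enumerate}
Part (i) also holds with $W(x_\infty)$ in place of $X_a$.
\end{theorem}

\begin{proof}
The case $a=0$ is standard. Otherwise put $W=W_{a/|a|}$, with density $f_0=e^{-U}$ as in Lemma \ref{logc}. Let
\[
Y_t=e^{-t/2}W+\sqrt{1-e^{-t}}\,G,
\]
so that $X_a=Y_{t_0}$ when $e^{-t_0/2}=|a|$. The density of $Y_t$ with respect to the GOE is $f_t=P_tf_0=:e^{-U_t}$. Here $P_t$ is the Ornstein--Uhlenbeck semigroup with generator $\frac1N\Delta-\frac12W\cdot\nabla$.

By Mehler's formula and Pr\'ekopa's theorem, $U_t$ is convex and invariant. The potential $U_t(W)+N\Tr W^2/4$ therefore has Hessian at least $N/2$. This gives (ii) by the Bakry--\'Emery criterion \cite{Led}.

The law of $Y_t$ solves the continuity equation with velocity $v_t=\nabla U_t/N$. The identity $\nabla P_t=e^{-t/2}P_t\nabla$ shows that $v_t$ is bounded and Lipschitz, with constants $C_{N,\beta}e^{-t/2}$. It also gives
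\[
v_t(Y_t)=N^{-1}e^{-t/2}\,\E_\beta[\nabla U(W)\mid Y_t].
\]
Let $\Phi_t$ solve $\dot\Phi_t=v_t(\Phi_t)$ with $\Phi_0=W$. Then $\Phi_t$ has the law of $Y_t$, and it converges to a GOE matrix $G'=\Phi_\infty$. By Lemma \ref{logc},
\begin{equation}\label{length}
\E\int_0^\infty\|\dot\Phi_t\|_1\,dt\le\frac2N\E_\beta\|\nabla U(W)\|_1\le C .
\end{equation}

Invariance under conjugation by diagonal sign matrices shows that $\nabla U_t$ is diagonal at diagonal matrices. So the flow keeps the eigenvectors of $W$ fixed. The eigenvalues solve $\dot\lambda_i=\partial_i\widehat U_t(\lambda)/N$, where $\widehat U_t(\lambda)=U_t(\operatorname{diag}\lambda)$.

The function $\widehat U_t$ is convex and symmetric. Hence $\partial_i\widehat U_t\ge\partial_j\widehat U_t$ whenever $\lambda_i>\lambda_j$. The spectrum of $W$ is almost surely simple, so the order is preserved and every gap is nondecreasing in $t$. Together with \eqref{length}, this proves (i) for the pair $(\Phi_{t_0},\Phi_\infty)$.

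For fixed $N$, the spectrum of $W(x_\beta)$ converges in law to that of $W(x_\infty)$ as $\beta\to\infty$. A subsequential limit of the couplings, with Fatou's lemma, proves the last assertion.
\end{proof}

Write $d_*=\sum_j|d_j|$. Monotonicity of the sequence $(d_i)$ gives
\begin{equation}\label{mono}
|d_i|\le\frac{d_*}{\min(i,n+1-i)},\qquad d_1\ge-\frac{d_*}n,\qquad d_n\le\frac{d_*}n .
\end{equation}
By (I4), the means of $\lambda_1(X_a)$ and $-\lambda_n(X_a)$ are thus at most $2+CN^{-1/2}$. Part (ii) and the limit $\beta\to\infty$ give, for each fixed $s>0$,
\begin{equation}\label{tail}
\PP(\|W(x_\infty)\|>2+s)\le e^{-Ns^2/5}.
\end{equation}

\subsection{Absence of Outliers}

To pass from \eqref{tail} to all of $A_\delta$, we perturb the disorder so that the ground state moves close to a chosen near-ground state. This costs less probability than an outlier does.

\begin{proof}[Proof of Theorem \ref{out}]
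Put $\alpha=\varepsilon/\sqrt{40\xi(1)}$ and $h=c_1\varepsilon^2\alpha$, with $c_1>0$ small. In this proof $C$ and $c_1$ depend only on $\xi$. Let $H'$ be an independent copy of $H$. Let $\mathcal O$ be the event that the field $(H+hH')/\sqrt{1+h^2}$ has $\|W\|>2+\varepsilon/2$ at its ground state. This field has the law of $H$, so \eqref{tail} gives
\[
\PP(\mathcal O)\le e^{-\varepsilon^2N/20}.
\]

Let $M=\E\max H$. Then $\E\max(H+hH')=\sqrt{1+h^2}\,M\le M+Ch^2N$. Let $\mathcal G$ be the set of regular $H$ such that $\max H\ge M-h^2N$ and such that the event
\begin{equation}\label{good}
H'\text{ is regular},\qquad\max(H+hH')\le M+2Ch^2N
\end{equation}
has conditional probability at least $3/4$ given $H$. By (I1), the Borell--TIS inequality and Markov's inequality, $\PP(\mathcal G^c)\le e^{-cN}$.

Let $\mathcal B$ be the event that $\|W(y)\|>2+\varepsilon$ for some $y\in A_{h^2}$. Fix $H\in\mathcal B\cap\mathcal G$ and such a $y$. With probability at least $1/4$, the field $H'$ satisfies both \eqref{good} and $H'(y)\ge0$. In that case let $x$ maximize $H+h(H'+\alpha\zeta_y)$. Comparing the values at $y$ and at $x$ gives
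\[
M-2h^2N+h\alpha N\xi(1)\le M+2Ch^2N+h\alpha N\xi(R(x,y)).
\]
On $[-1,1]$ we have $\xi(1)-\xi(q)\ge(1-|q|)/C$ if $\xi$ is even, and $\xi(1)-\xi(q)\ge(1-q)/C$ otherwise. So $|x-y|^2\le CNh/\alpha$, after a change of sign in the even case.

By regularity, the matrix $W$ of the field $(H+h(H'+\alpha\zeta_y))/\sqrt{1+h^2}$ at $x$ has norm at least
\[
\frac{2+\varepsilon-C\sqrt{h/\alpha}-Ch}{\sqrt{1+h^2}}>2+\frac\varepsilon2,
\]
provided $c_1$ is small. Thus $\mathcal O$ has conditional probability at least $1/4$ when $H'$ is replaced by $H'+\alpha\zeta_y$.

The law of $H'+\alpha\zeta_y$ has density $\exp(\alpha H'(y)-\alpha^2N\xi(1)/2)$ with respect to the law of $H'$. This density has second moment $e^{\alpha^2N\xi(1)}=e^{\varepsilon^2N/40}$. By Cauchy--Schwarz, $\PP(\mathcal O\mid H)\ge\frac1{16}e^{-\varepsilon^2N/40}$ on $\mathcal B\cap\mathcal G$. Therefore
\[
\PP(\mathcal B)\le16e^{-\varepsilon^2N/40}+e^{-cN}.
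\]
Since $h^2$ is a constant multiple of $\varepsilon^6$, the theorem follows.
\end{proof}

\section{Universality}

It remains to bound the mean of the top eigenvalue from below. Define
\[
\Lambda(a)=\E_\beta\lambda_1(X_a),\qquad|a|\le1,
\]
and let $u_a$ be a unit top eigenvector of $X_a$.

\begin{lemma}\label{interp}
If $|a|\le1$ and $|a+b|\le1$, then
\[
\Lambda(a)-\Lambda(a+b)=\int_0^1\E_\beta\big[u_{a+\tau b}^TF_b\,u_{a+\tau b}\big]\,d\tau .
\]
\end{lemma}

\begin{proof}
We may assume $b\neq0$. Let $\Psi$ be smooth with bounded derivatives, and let $|a'|<1$. Gaussian integration by parts and \eqref{cov} give
\begin{align*}
\E_\beta\Tr W_b\nabla\Psi(X_{a'})&=\tfrac2N(a'\cdot b)\,\E_\beta\Delta\Psi(X_{a'})-\E_\beta\Tr F_b\nabla\Psi(X_{a'}),\\
\E_\beta\Tr G\,\nabla\Psi(X_{a'})&=\tfrac2N\sqrt{1-|a'|^2}\;\E_\beta\Delta\Psi(X_{a'}).
\end{align*}
The term with $F_b$ comes from differentiating $Z^{-1}$. The factor $e^{\beta H(x_0)}$ does not contribute, since $H(x_0)$ is uncorrelated with $W_b$.

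The derivative of $X_{a'}$ in direction $b$ is $W_b-(a'\cdot b)(1-|a'|^2)^{-1/2}G$. So the Laplacians cancel, and the derivative of $\E_\beta\Psi(X_{a'})$ is $-\E_\beta\Tr F_b\nabla\Psi(X_{a'})$. Integrate along the segment, whose interior lies in the open ball.

Now let $\Psi$ run through mollifications of $\lambda_1$. Given $H$, the matrix $X_{a'}$ has a density. Hence $\nabla\Psi(X_{a'})\to u_{a'}u_{a'}^T$ boundedly and almost surely.
\end{proof}

\subsection{Matrices with a GOE Component}

\begin{proposition}\label{inside}
Fix $\theta_0<1$ and $\varepsilon>0$. Uniformly in $\beta<\infty$ and $|a|\le\theta_0$,
\[
\Lambda(0)-\Lambda(a)\le N^{-3/4+\varepsilon}.
\]
\end{proposition}

\begin{proof}
We may assume that $\varepsilon$ is small. Let
\[
D=\sup_{|a|\le\theta_0}\big(\Lambda(0)-\Lambda(a)\big)\ge0,\qquad\kappa=2D+N^{-1/2+\varepsilon/2},\qquad z=2+\mathrm i\kappa .
\]
In the coupling of Theorem \ref{couple} we have $\lambda_1(X_a)\ge\lambda_j(G')-d_j$. Taking $j=\lfloor\sqrt N\rfloor$ and using \eqref{mono} and (I4) gives $D=o(1)$. We will show that $D\le C\kappa^{3/2}$. All estimates are uniform in $\beta$ and $a$.

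Fix $a$ with $|a|=\theta\in(0,\theta_0]$. Write
\[
V=W_a,\qquad s=1-\theta^2,\qquad X=V+\sqrt s\,G,\qquad Q=(X-z)^{-1},\qquad m=N^{-1}\Tr Q .
\]

\emph{Step 1: a priori bounds.} We claim that with overwhelming probability
\begin{equation}\label{apriori}
\|V\|\le2\theta+o(1),\quad|\lambda_1(X)-2|\le\kappa,\quad m=-1+o(1),\quad\Im m\le C\sqrt\kappa .
\end{equation}
The first two bounds follow from Theorem \ref{couple}(ii), the bound on the means after \eqref{mono}, and the definition of $D$.

For the third, Theorem \ref{couple}(i) shows that $\E_\beta m$ is within $C/(N\kappa^2)=o(1)$ of its GOE value. That value is $-1+o(1)$ by (I4). Since $m$ is $N^{-1/2}\kappa^{-2}$-Lipschitz, it lies within $N^{-\varepsilon/2}$ of its mean with overwhelming probability.

For the fourth, let $j=\lceil n/2\rceil$. By \eqref{mono}, $\E|d_j|\le C/N$. Both $\lambda_j(X)$ and $\lambda_j(G')$ concentrate on the scale $N^{-1/2}$, so $d_j\ge-\kappa$ with overwhelming probability. By monotonicity, $\lambda_i(X)\le\lambda_i(G')+\kappa$ for all $i\le j$. The function
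\[
\psi(\lambda)=\frac{\kappa}{(2-\lambda)_+^2+\kappa^2}
\]
is nondecreasing, dominates $\Im(\lambda-z)^{-1}$, and satisfies $\psi(\lambda+\kappa)\le3\psi(\lambda)$. Hence
\[
\Im m\le\frac2N\sum_{i\le j}\psi(\lambda_i(X))\le\frac6N\sum_i\psi(\lambda_i(G'))\le C\sqrt\kappa .
\]
The last step uses the counting bound in (I4) on dyadic scales. This proves \eqref{apriori}.

Let $\E_G$ and $\PP_G$ refer to $G$ alone, and put $g=\E_Gm$. Note that $|m|\le1/\kappa$. By Markov's inequality there is an event $\Omega$ of overwhelming probability, determined by $V$, on which
\[
\|V\|\le2\theta+o(1),\quad g=-1+o(1),\quad\Im g\le C\sqrt\kappa,\quad\PP_G(|\lambda_1(X)-2|>\kappa)\le N^{-1}.
\]

\emph{Step 2: delocalization.} Fix $V$ in $\Omega$ and set $\omega=z+sg$. Then $\Im\omega\le C\sqrt\kappa$ and
\begin{equation}\label{gap}
\Re\omega-\|V\|\ge1+\theta^2-2\theta-o(1)\ge\tfrac12(1-\theta_0)^2 .
\end{equation}
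Work in an eigenbasis of $V$, with eigenvalues $v_i$. By sign symmetry, $\E_GQ$ is diagonal. Integration by parts in the identity $(X-z)Q=I$ gives
\begin{equation}\label{sce}
(v_i-\omega)\E_GQ_{ii}=1+\eta_i,\qquad\eta_i=s\,\E_G[(m-g)Q_{ii}]+\frac sN\E_G(Q^2)_{ii}.
\end{equation}
Let $\phi_i=\E_G\Im Q_{ii}$. The Ward identity $\sum_k|Q_{ik}|^2=\Im Q_{ii}/\kappa$ and the Gaussian Poincar\'e inequality give
\[
\Var_GQ_{ii}\le\frac2{N\kappa^2}\E_G(\Im Q_{ii})^2\le\frac2{N\kappa^2}\big(\phi_i^2+\Var_GQ_{ii}\big),\qquad\Var_Gm\le\frac2{N^2\kappa^4}.
\]
Since $N\kappa^2\ge N^\varepsilon$, these variances are $o(\phi_i^2)$ and $o(1)$ respectively. Also $|\E_G(Q^2)_{ii}|\le\phi_i/\kappa$. So $|\eta_i|=o(\phi_i)$.

Divide \eqref{sce} by $v_i-\omega$ and take imaginary parts. By \eqref{gap}, $\phi_i\le C\Im\omega+o(\phi_i)$. Thus $\E_G\Im Q\preceq C\sqrt\kappa\,I$. When $|\lambda_1(X)-2|\le\kappa$ we have $u_au_a^T\preceq2\kappa\Im Q$. Therefore
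\[
\E_G\,u_au_a^T\preceq C\kappa^{3/2}I\qquad\text{on }\Omega .
\]

\emph{Step 3: closing the estimate.} The matrix $F$ is positive semidefinite and depends only on $H$. Lemma \ref{force} gives
\[
\E_\beta\,u_a^TFu_a\le C\kappa^{3/2}\E_\beta\Tr F+\E_\beta[\one_{\Omega^c}\Tr F]\le C\kappa^{3/2}.
\]
Apply Lemma \ref{interp} on the segment from $0$ to $a$ and use $F_a\preceq\sigma F$. This yields
\[
D\le C\big(2D+N^{-1/2+\varepsilon/2}\big)^{3/2}.
\]
Since $D=o(1)$, we conclude that $D\le CN^{-3/4+3\varepsilon/4}$.
\end{proof}

\subsection{Proof of the Universality Theorem}

We now connect $\bar a$ to the interior of the unit ball. Along this path the force will have a sign, except for the contribution of overlaps near $\pm1$. To measure that contribution, for $\rho\in(0,1)$ set
\[
T_\beta(a)=\frac\beta N\,\E_\beta\big\langle(u_a\cdot y)^2\,\one_{|R|>1-\rho}\big\rangle .
\]
By Lemma \ref{force}, $T_\beta(a)\le C$ uniformly in $\beta$ and $a$. The appendix proves the following improvement.

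\begin{lemma}\label{near}
Assume \eqref{A}. Let $a$ range over vectors with $|a|<1$ such that $a-\bar a$ has finite support.
\begin{enumerate}
\item[(i)] For fixed $\beta<\infty$, there is $\rho$ such that $T_\beta(a)\le C/N$.
\item[(ii)] If $\lambda_+<0$, there is $\rho$ such that $\limsup_{\beta\to\infty}T_\beta(a)\le C/N$.
\end{enumerate}
In both cases $\rho$ and $C$ are independent of $N$ and $a$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\rho$ from Lemma \ref{near} and $p,p'$ from \eqref{A}. For $t>0$, let $b$ be the vector supported on $\{p,p'\}$ for which
\[
k_b(q)=t\,q^{p-2}\big(1-\rho-q^{p'-p}\big).
\]
Since $p$ is even, $k_b(q)\ge0$ for $|q|\le1-\rho$. On the other hand,
\[
\bar a\cdot b=k_b(1)/\sigma=-t\rho/\sigma<0 .
\]
As $|b|=O(t)$, we can fix $t$ independent of $N$ so that $\theta_0:=|\bar a+b|<1$. Lemma \ref{interp} gives
\[
\Lambda(\bar a)-\Lambda(\bar a+b)\ge-C\int_0^1T_\beta(\bar a+\tau b)\,d\tau .
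\]
Combining this with Proposition \ref{inside}, we obtain for $\beta<\infty$
\[
\E\lambda_1(G)-\E\lambda_1(W(x_\beta))\le N^{-3/4+\varepsilon/2}+C\int_0^1T_\beta(\bar a+\tau b)\,d\tau .
\]
For fixed $\beta$, the integral is $O(1/N)$ by Lemma \ref{near}(i).

For the ground state, let $\beta\to\infty$ at fixed $N$. The left side converges by dominated convergence. By Lemma \ref{near}(ii) and the reverse Fatou lemma, the integral has upper limit $O(1/N)$.

In both cases the coupling of Theorem \ref{couple} therefore satisfies $\E d_1\le2N^{-3/4+\varepsilon/2}$. Let $j=\lceil n/2\rceil$. Monotonicity gives $\max_{i\le j}|d_i|\le d_1+2|d_j|$, and \eqref{mono} gives $\E|d_j|\le C/N$. This proves the theorem.
\end{proof}

\appendix
\section{Proof of Lemma \ref{near}}

\emph{Part (i).} If $H$ is regular, the Gibbs density is at most $e^{2\beta CN}$. The set $\{|R|>1-\rho\}$ has uniform measure at most $(C\rho)^{n/2}$. Since $(u_a\cdot y)^2\le N$,
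\[
T_\beta(a)\le\beta\big(e^{2\beta CN}(C\rho)^{n/2}+e^{-cN}\big).
\]
This is exponentially small once $\rho$ is small in terms of $\beta$.

\emph{Part (ii).} Let $\mathcal E(\delta)$ be the rotation invariant event on which:
\begin{enumerate}
\item[(a)] $\hs H(y)\preceq-\delta I$ whenever $R(x,y)\ge1-\rho$ for some $x\in A_\delta$;
\item[(b)] if $\xi$ is not even, no $x,y\in A_\delta$ have $R(x,y)\le-1+\rho$.
\end{enumerate}

\emph{Step 1: the event is likely.} We show that $\PP(\mathcal E(3\delta))\ge1-e^{-cN}$ for small fixed $\rho$ and $\delta$. Condition (a) follows from \eqref{top}, regularity and $\lambda_+<0$.

For (b), split $\xi$ and $H$ into even and odd parts. By (I2), the function $t\mapsto\GS(\xi_{\rm even}+t\xi_{\rm odd})$ is concave on $[0,\infty)$. It tends to infinity, so it is strictly increasing. In particular $\GS(\xi_{\rm even})<\GS(\xi)$. If $H$ is regular and a pair $x,y\in A_{3\delta}$ violates (b), then
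\[
H_{\rm even}(x)=\tfrac12\big(H(x)+H(-x)\big)\ge\max H-(3\delta+C\sqrt\rho)N .
\]
For small $\rho$ and $\delta$, this has exponentially small probability by Borell--TIS.

\emph{Step 2: the contribution of $\mathcal E(\delta)^c$.} For $|t|\le1/N$, adding $t\zeta$ changes $H$ by $O(1)$ and $\hs H$ by $O(1/N)$, uniformly on $S_N$. Hence
\[
\chi(H)=\frac N2\int_{-1/N}^{1/N}\one\{H+t\zeta\notin\mathcal E(2\delta)\}\,dt
\]
equals $1$ outside $\mathcal E(\delta)$ and $0$ on $\mathcal E(3\delta)$. It satisfies the hypothesis of Lemma \ref{force}. So $\mathcal E(\delta)^c$ contributes at most $\E_\beta[\chi\Tr F]\le Ce^{-cN/2}$ to $T_\beta(a)$, uniformly in $\beta$.

\emph{Step 3: the limit on $\mathcal E(\delta)$.} From now on $N$ is fixed. Define $X_a(x)$ as $X_a$, with $x$ in place of $x_0$ and with $G$ the compression of an independent $N\times N$ GOE matrix to $x^\perp$. Let $u(x)\perp x$ be its top eigenvector. By rotation invariance, the remaining part of $T_\beta(a)$ is $N^{-1}\E J_\beta$, where
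\[
J_\beta=\one_{\mathcal E(\delta)}\,\beta\big\langle(u(x)\cdot y)^2\,\one_{|R(x,y)|>1-\rho}\big\rangle
\]
and $x,y$ are independent Gibbs samples. If $\xi$ is even, the integrand does not depend on the signs of $x$ and $y$, and we choose these signs freely below.

On $\mathcal E(\delta)$ we have $B:=-\hs H(x_\infty)\succeq\delta I$. By Laplace's method, $\sqrt\beta(x-x_\infty)$ and $\sqrt\beta(y-x_\infty)$ converge, with all moments, to independent centered Gaussian vectors in $x_\infty^\perp$ with covariance $B^{-1}$. The top eigenvalue of $X_a(x_\infty)$ is almost surely simple, so $u(x)u(x)^T$ is continuous at $x_\infty$. Since $u(x)\cdot y=u(x)\cdot(y-x)$, almost surely
\[
\lim_{\beta\to\infty}J_\beta=2\,\one_{\mathcal E(\delta)}\,u(x_\infty)^TB^{-1}u(x_\infty)\le2/\delta .
\]

\emph{Step 4: domination.} It remains to bound $J_\beta$, for $\beta\ge1$, by one integrable variable. Let $w(x)=\max H-H(x)$, and work on $\mathcal E(\delta)$.

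Suppose that $x,y\in A_\delta$ and $R(x,y)\ge1-\rho$. By (a), $H$ is $\delta$-strongly concave along the geodesic between them. Its value at the midpoint is at most $\max H$, so
\begin{equation}\label{well}
|x-y|^2\le\frac4\delta\big(w(x)+w(y)\big).
\end{equation}
Pairs in $A_\delta$ with $R(x,y)\le-1+\rho$ are excluded by (b), or reduce to this case by a change of sign. If one of the points lies outside $A_\delta$, then $(u(x)\cdot y)^2\le N\le(w(x)+w(y))/\delta$. Altogether,
\[
J_\beta\le8\delta^{-1}\one_{\mathcal E(\delta)}\,\beta\langle w\rangle .
\]

Cover $S_N$ by finitely many sets within which all overlaps are at least $1-\rho$. For $t\le\delta N$, \eqref{well} shows that each of them meets $\{w\le t\}$ in a set of diameter at most $\sqrt{8t/\delta}$. So $\{w\le t\}$ has measure at most $C_Nt^{n/2}$ for all $t>0$, and
\[
\int\beta w\,e^{-\beta w}\,dy\le C_N\beta^{-n/2}.
\]
Let $K=\sup_{S_N}\|\hs H\|$. Taylor expansion at $x_\infty$ gives $\int e^{-\beta w}dy\ge c_N(\beta(1+K))^{-n/2}$. Hence $J_\beta\le C_N(1+K)^{n/2}$, which is integrable because $K$ has Gaussian tails.

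Dominated convergence now gives $\lim_{\beta\to\infty}\E J_\beta\le2/\delta$. With Step 2, this proves (ii). \qed

\end{document}
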